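\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\HFr}{HF_{\mathrm{red}}}

\begin{document}

\title{Stein cobordisms and the $K3$ threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine which genus one open books with connected binding,
which Brieskorn manifolds and which prequantisation bundles receive a
Stein cobordism from every contact $3$-manifold. In each case the
dividing line is given by the $K3$ surface.
\end{abstract}

\subjclass[2020]{53D35; 32S25, 57K33, 57R17}

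\maketitle

\section{Introduction}
Building on Eliashberg's symplectic caps~\cite{elia04}, Geiges and
Zehmisch~\cite{geze17} found a dichotomy for symplectic surface bundles
over the circle. Sphere bundles are rigid, whereas any two bundles of
positive genus are joined by a connected symplectic cobordism. These
cobordisms are assembled by fibre sums along closed surfaces, so they are
far from exact. The exact counterpart of a surface bundle is an open book.
We ask where rigidity ends if one insists on Stein cobordisms between
the corresponding contact manifolds.

\begin{defn}
Contact manifolds are closed, connected, cooriented and
$3$-dimensional. We write $M\preceq M'$ if there is a Stein
(equivalently, Weinstein) cobordism with concave end $M$ and convex end~$M'$.
We call $M'$ \textbf{maximal} if $M\preceq M'$ for every~$M$.
\end{defn}

A maximal contact manifold is Stein fillable, and every Stein domain of
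complex dimension~$2$ is a subdomain of one of its Stein fillings.
At the other extreme, an overtwisted manifold lies below every contact
manifold~\cite{etho02}.

Write $M(S,\phi)$ for the contact manifold supported by the open book with
page $S$ and monodromy~$\phi$. Let $Q$ be the torus with an open disc removed,
and $t_\delta$ the right-handed Dehn twist along its boundary. Then
$t_\delta^2$ is the total monodromy of the elliptic $K3$ surface with
a section removed. Our main result says that reflection in this element
exchanges the two ends of the cobordism relation.

\begin{thm}
\label{thm:torus}
The contact manifold $M(Q,\phi)$ is maximal if and only if
$M(Q,t_\delta^2\phi^{-1})$ is overtwisted.
\end{thm}

The overtwisted open books with page $Q$ are known explicitly, so this is a
complete classification. It leads to complete answers for two families of
unbounded genus. Let $\Sigma(p,q,r)$ be the link of the singularity
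$x^p+y^q+z^r=0$. Let $Y_{g,k}$ be the circle bundle of Euler number $-k<0$
over the surface of genus~$g$, with its prequantisation contact structure.

\begin{thm}
\label{thm:brieskorn}
For $2\leq p\leq q\leq r$, the link $\Sigma(p,q,r)$ is maximal if and only if
\[ \frac1p+\frac1q+\frac2r<1.\]
Otherwise its exact fillings have bounded Betti numbers.
\end{thm}

In particular, the only Brieskorn homology spheres $\Sigma(p,q,r)$ that
fail to be maximal are $\Sigma(2,3,5)$, $\Sigma(2,3,7)$ and $\Sigma(2,3,11)$.

\begin{thm}
\label{thm:bundle}
The bundle $Y_{g,k}$ is maximal if and only if $k<2g-2$.
Otherwise its exact fillings have bounded Betti numbers.
\end{thm}

Polarised projective surfaces $(X,H)$ with given $H^2$ and $K\cdot H$ form a
bounded family. The symplectic analogue fails for all positive values of these
two numbers that the adjunction formula allows.

\begin{cor}
\label{cor:closed}
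Let $d,\kappa$ be positive integers of the same parity. Every
$4$-dimensional Liouville domain with connected boundary embeds, after
rescaling, into a closed symplectic $4$-manifold $(X,\omega)$ with
$[\omega]$ integral, $[\omega]^2=d$ and $K\cdot[\omega]=\kappa$.
\end{cor}

The question whether maximal contact manifolds exist was raised
in~\cite{bcs15} and \cite[Remark~1.8]{coet20}; see also \cite{laza20,mozh}.
Existence is proved below along the way, but our aim is to find the exact
point where maximality sets in. The bounds on Betti numbers come from the
Calabi--Yau and uniruled caps of Li--Mak--Yasui~\cite{lmy17}. Our theorems show
that, in these families, such bounds cannot be extended by a single step.

Arbitrarily large Stein fillings were first found by Baykur and
Van Horn-Morris~\cite{bavh15}. For singularity links see~\cite{bnp},
and for examples of support genus one see~\cite{lines}. Baykur, Monden and
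Van Horn-Morris~\cite{bmv17} showed that the standard monodromy of $Y_{g,k}$
has arbitrarily long positive factorisations precisely when $k\leq 2g-4$.
We borrow from \cite{bavh15,bmv17} the device of cancelling powers of Dehn
twists by a conjugation. Factorisations on a fixed page reach neither the line
$k=2g-3$ nor the page~$Q$, however. Our additional tool is a pair of pants
that spirals over a one-holed torus, a relative of the folding of convex
surfaces in~\cite{hond00}.

\begin{rem}
By Theorem~\ref{thm:torus}, every surface of positive genus is the page of a
maximal open book. Planar open books are never maximal, since their fillings
have $b_2^+=0$~\cite{etny04}. This is the Stein analogue of the dichotomy
in~\cite{geze17}. We do not characterise maximality among all
contact $3$-manifolds, and we do not treat higher dimensions.
\end{rem}

\section{The building blocks}
\subsection{Open books}
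\label{subsection:books}
For background see~\cite{etny06}. We write $t_c$ for the right-handed Dehn
twist along~$c$, and we compose from right to left. For mapping classes of a
page $S$ we write $\phi\leq\phi'$ if $\phi^{-1}\phi'$ is a product of
right-handed twists along homologically non-trivial curves. This relation is
invariant under left and right multiplication. Since such twists are Legendrian
surgeries, it implies $M(S,\phi)\preceq M(S,\phi')$. Also,
$M(S,\phi)\preceq M(S',\phi)$ if $S'$ is obtained from $S$ by attaching
$1$-handles.

On $Q$ we fix curves $a,b$ meeting in one point. The element
$\iota=(t_at_b)^3=(t_bt_a^2)^2$ is central, and
$t_\delta=\iota^2=(t_a^3t_b)^3$.

The link $\Sigma(p,q,r)$ is supported by the open book whose page is the fibre
of the $(p,q)$ torus link and whose monodromy is the $r$th power of the
monodromy $h$ of that link, cf.~\cite{cnp06}. For $p=2$ we have
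$h=t_1\cdots t_{q-1}$, where $t_i=t_{c_i}$ for a chain of curves
$c_1,\ldots,c_{q-1}$. Moreover,
\begin{equation}
\label{eqn:mono}
\Sigma(p,q,r)\preceq\Sigma(p',q',r')\quad\text{if }p\leq p',\ q\leq q',\
r\leq r'.
\end{equation}
Indeed, add to the larger polynomial a small generic linear combination
of $x^p,y^q,z^r$. The zero set is smooth away from the origin, and its part
between a tiny sphere and the unit sphere is the desired cobordism.

The next lemma is a form of the argument in~\cite{etho02}.

\begin{lem}
\label{lem:cofinal}
Every $M$ satisfies $M\preceq\Sigma(p,q,r)$ for all sufficiently large $p,q,r$.
\end{lem}

\begin{proof}
Write $M=M(S,\phi)$, where $S$ has genus $g\geq1$ and connected boundary.
With $h=t_1\cdots t_{2g}$, the boundary twist equals $h^{4g+2}$. It is central,
so $t_c^{\pm1}\leq h^{4g+2}$ for every non-separating curve~$c$. These twists
generate the mapping class group. Hence $\phi\leq h^N$ and
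$M\preceq\Sigma(2,2g+1,N)$ for some~$N$. Now use~\eqref{eqn:mono}.
\end{proof}

\subsection{Ribbons}
A \emph{ribbon} in $M$ is a Liouville hypersurface in the sense
of~\cite{avde21}. This is a compact oriented surface $F$ on which some contact
form restricts to a form $\lambda$ with $\rmd\lambda>0$ and
$\lambda|_{\partial F}>0$. The Reeb flow gives a collar
\[ H=F\times[-\eta,\eta]\quad\text{with contact form}\quad \rmd t+\lambda.\]
For a mapping class $\phi$ of $F$, let $M[F,\phi]$ be the result of replacing
$H$ by the complement of the collar of a page in $M(F,\phi)$. Smoothly, this
means regluing $H$ by $\phi$ along its top. We use three known facts.

\vspace{1mm}

(R1) A graph in $F$ all of whose complementary regions meet $\partial F$ has
a Legendrian realisation, as close as we like to a given level of~$H$.
(Move it in the completion of $F$ until $\lambda$ is exact on it, lift it,
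and apply the Liouville contraction.) For a homologically non-trivial curve the
realisation is unique up to Legendrian isotopy. If $\phi$ is a word in twists
$t_c^{\pm1}$ along such curves, then $M[F,\phi]$ is obtained by contact
$(\mp1)$-surgeries along their realisations on successive levels. In
particular, $M[F,\phi]=M(S,\phi\psi)$ if $M=M(S,\psi)$ and $F$ lies in a page.

(R2) There is a Weinstein cobordism from $M\sqcup M(F,\phi)$ to $M[F,\phi]$,
by the main theorem of~\cite{avde21}. Hence
\[ M(F,\phi)\preceq M[F,\phi]\quad\text{if $M$ is Stein fillable.}\]

(R3) After rounding corners, $H$ has convex boundary with dividing set
$\partial F\times\{0\}$. With this boundary condition the handlebody carries
only one tight contact structure up to isotopy~\cite{tori00}.

\subsection{Staircases}
Suppose the one-holed torus $Q$ is a ribbon in~$M$, and the non-separating
curve $a$ has a neighbourhood $A=[-1,1]\times S^1$ in $Q$ on which
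$\lambda=s\,\rmd\theta$. Cut $Q$ along~$a$, and prolong each of the two new
ends across the other half of~$A$. This gives a pair of pants $P$ and an
immersion $\pi\co P\to Q$ that is two-to-one over $A$ and injective elsewhere.
Let $x,y\subset P$ be the two preimages of~$a$, and let $z$ be parallel to the
third boundary component.

Choose $f\co P\to(-\eta,\eta)$ locally constant over $A$ and
near~$\partial Q$, with $f(x)<f(y)$. Then $(\pi,f)$ embeds $P$ into the collar
$H$ of~$Q$. The induced form is $\pi^*\lambda+\rmd f$, so $P$ is a ribbon.

\begin{defn}
We call $P$ a \textbf{staircase} over $(Q,a)$. There are two kinds,
since either preimage of $a$ may be taken as the lower curve~$x$.
\end{defn}

The boundary parallel curve $\delta$ has no Legendrian realisation on~$Q$.
Its lift $z$, on the other hand, is homologically non-trivial in~$P$.

\begin{lem}
\label{lem:stair}
For a staircase $P$ over $(Q,a)$, any $m\geq0$ and any $n\in\Z$ we have
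\[ M[P,t_z^mt_x^n]=M[Q,t_\delta^mt_a^n].\]
\end{lem}

\begin{proof}
Use (R1) in a thin collar of~$P$, with the copies of $x$ on the lowest levels.
These are circles $a\times\{t\}$ with $t<f(x)$. They can be pushed down to the
bottom of $H$ without meeting the copies of~$z$. So it suffices to consider
$n=0$.

The staircase is horizontal near $\partial Q$. Therefore the $m$ copies of~$z$,
with their contact framing, are smoothly isotopic in $H$ to $m$ copies of
$\delta$ on different levels, with the surface framing. Thus Legendrian surgery
along them reglues $H$ by~$t_\delta^m$. The resulting contact structure on the
handlebody is tight, because $H$ embeds into $M(Q,\mathrm{id})$, which is Stein
fillable and remains so after the surgery. Now apply~(R3).
\end{proof}

The staircase also allows us to trade stabilisations of a Legendrian knot for
boundary twists.

\begin{lem}
\label{lem:destab}
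Let $a$ be a non-separating curve on a page of $M=M(Q,\phi)$, realised as a
Legendrian knot. Let $M'$ be the result of Legendrian surgery along an
$m$-fold stabilisation of~$a$, with any choice of signs. Then
$M'\preceq M(Q,t_\delta^mt_a\phi)$.
\end{lem}

\begin{proof}
Let $a'$ be a single stabilisation of~$a$, of either sign. We shall find a
Legendrian surgery in the complement of $a'$ that turns $M$ into
$M(Q,t_\delta\phi)$ and makes $a'$ Legendrian isotopic to the curve $a$ on a
page. Further stabilisations can be made in a small neighbourhood of~$a'$, and
disjoint surgeries commute. So the lemma then follows by induction.

We may take the page as a ribbon with $\lambda=s\,\rmd\theta$ near~$a$. Let $P$
be a staircase over it. Choose a theta graph in $P$ with edges $e_1,e_2,e_3$
such that $e_1\cup e_2$, $e_1\cup e_3$, $e_2\cup e_3$ represent $x,y,z$,
respectively. We draw $y$ and $z$ as smooth curves that share $e_3$ and branch
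tangentially at its ends, and we realise the graph as a Legendrian graph.

Near $e_3$ take coordinates in which the contact form is $\rmd u-p\,\rmd q$ and
$e_3$ is a segment of the $q$-axis. In $P$ the curves $y$ and $z$ touch without
crossing, so the difference of the slopes $p$ of $e_1$ and $e_2$ has the same
sign at both ends of~$e_3$. In the front projection to the $(q,u)$-plane,
therefore, $e_1$ branches off above $e_2$ at one end, and below $e_2$ at the
other. Push $y$ slightly upwards with the Reeb flow. Its front now runs just
above that of $z$ along~$e_3$, and crosses it once near one end.

Perform Legendrian surgery along~$z$. By Lemma~\ref{lem:stair} this gives
$M(Q,t_\delta\phi)$. The knot $y$ can be moved further up in the collar of $P$
and then isotoped to a circle $a\times\{t\}$ with $t>f(y)$. From there it can
be moved to the page at the top of~$H$. All this happens in the complement
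of~$z$.

Next, slide $y$ over $z$ at a point of~$e_3$. By the Legendrian handle slide of
Ding and Geiges~\cite{dige09}, see also~\cite{camu19}, the knot $y$ is
Legendrian isotopic in the surgered manifold to the cusp sum $y'$ of $y$ and a
Legendrian push-off of~$z$. Here the cusp sum is formed by replacing the two
parallel strands by two cusps facing each other. Regard $y'$ as a knot in~$M$,
and retract the cusps to the ends of~$e_3$. We obtain the front of~$x$, except
that at one end the two branches cross just before they meet in their cusp.
This is the connected sum of $x$ with an unknot of Thurston--Bennequin
invariant~$-2$. So $y'$ is a stabilisation of~$x$, and hence of~$a$.

If $x$ is oriented like the adjacent boundary component of~$P$, the sign of
this stabilisation is determined by the local picture. The two kinds of
staircase induce opposite orientations on~$a$, so both signs occur.
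\end{proof}

\subsection{Two obstructions}
\label{subsection:obstructions}
Suppose $M'$ has a strong symplectic cap that is Calabi--Yau, meaning that
$c_1$ is torsion, or uniruled, meaning that $c_1$ pairs positively with the
relative symplectic class. Then the exact fillings of $M'$ have bounded Betti
numbers \cite[Theorems 1.3 and~1.8]{lmy17}. By the Mayer--Vietoris sequence the
same holds for every $M\preceq M'$. In particular, such an $M$ is not maximal.

This applies to $M'=\Sigma(p,q,r)$ for the five triples
\begin{equation}
\label{eqn:K3}
(2,3,12),\quad(2,4,8),\quad(2,6,6),\quad(3,3,6),\quad(4,4,4).
\end{equation}
Indeed, for these the surface $x^p+y^q+z^r=w^r$ in the weighted projective
space with weights $(r/p,r/q,1,1)$ resolves to a $K3$ surface. It contains the
Milnor fibre in its affine part, and the symplectic form of the Milnor fibre
extends to a K\"ahler form as in~\cite{lima97}. The complement is a cap with
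$c_1=0$.

The second obstruction comes from Heegaard Floer homology.

\begin{lem}
\label{lem:floer}
If $M$ is maximal, then $\HFr(M)$ has rank at least~$2$.
\end{lem}

\begin{proof}
By maximality, $(M,\xi)$ has a Stein filling $W$ with $b_2^+>0$ and $c_1\neq0$.
The $\mathrm{Spin}^c$ structures of the Stein structure and its conjugate are
then distinct. They define two maps $HF^+(-M)\to HF^+(S^3)$. By
\cite[Theorem~4]{plam04}, each map is non-zero on the corresponding one of the
contact classes $c^+(\xi)$, $c^+(\overline{\xi})$, and zero on the other.
Since $b_2^+>0$, both maps factor through $\HFr(-M)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:torus}}
We first show that every contact manifold lies below some open book with
page~$Q$. Then we construct manifolds that lie above all these open books.

\subsection{Reduction to genus one}
\begin{prop}
\label{prop:genus-one}
Every $M$ satisfies $M\preceq M(Q,t_\delta^\ell)$ for some $\ell>0$.
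\end{prop}

\begin{proof}
By Lemma~\ref{lem:cofinal} we may assume that $M=\Sigma(p,p+1,n)$ with
$p\geq3$ and $n=p^2+p-1$. As an oriented manifold this is the Seifert space
\[ M\Bigl(-2;\frac1p,\frac{p}{p+1},\frac{n-1}{n}\Bigr),\]
because the three fractions $r_i$ add up to $2-1/(p(p+1)n)$. Tosun
\cite[Theorem~1.1]{tosu20} has shown that for $r_1+r_2+r_3<2$ the number of
isotopy classes of tight contact structures on $M(-2;r_1,r_2,r_3)$ is
$|\prod(w+1)|$. The product is taken over the entries $w\leq-2$ of the continued
fractions of the $-1/r_i$. In our case one entry is $-p$ and all others
are~$-2$, so there are $p-1$ tight structures.

We now exhibit all of them. In $S^3=M(Q,t_at_b)$ the curves $a,b$ on a page are
unknots with page framing~$-1$. The page is a plumbing of two Hopf bands. So
$b$ is a meridian of the push-offs of $a$ to one side of the page, and unlinked
from those to the other side. Take $p+1$ copies of $a$ on pages to the first
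side, and $n-1$ copies on pages to the second side. Stabilise $b$ a total of
$p-2$ times, and perform Legendrian surgery on the whole link.

Smoothly, each bunch of parallel copies amounts to a single rational surgery.
We obtain a chain of three unknots with coefficients
\[ -p,\qquad -1-\frac1{p+1}=-2+\frac p{p+1},\qquad -\frac n{n-1},\]
which describes our Seifert space. The $p-1$ possible rotation numbers of the
stabilised knot give Stein structures with distinct first Chern classes on the
same $4$-manifold. By~\cite{lima97} the induced contact structures are pairwise
non-isotopic. Hence one of them is that of~$M$.

Thus $M$ is obtained from an open book with page $Q$ by Legendrian surgery
along a stabilisation of~$b$. By Lemma~\ref{lem:destab} we have
$M\preceq M(Q,\phi)$ for some~$\phi$. Finally,
$t_a^{\pm1},t_b^{\pm1}\leq t_\delta$, so $\phi\leq t_\delta^\ell$ for
large~$\ell$.
\end{proof}

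\subsection{A criterion for maximality}
\begin{prop}
\label{prop:criterion}
Let $M=M(S,\psi)$ be Stein fillable. Let $P_0$ be a pair of pants in the
interior of~$S$, with connected complement and oriented boundary
$x\cup y\cup z$. Suppose that, up to isotopy,
\[ \psi(z)=x\quad\text{and}\quad\psi(x)=-y.\]
Then $M(S,t_x^{-j}\psi)$ is maximal for every $j\geq0$.
\end{prop}

\begin{proof}
We show that $P_0$, slightly enlarged, is isotopic to a staircase in~$M$.

Choose annuli $A_x,A_y\cong[-3,3]\times S^1$ around $x,y$, with oriented
coordinates $(s,\theta)$ such that $P_0\cap A_x=\{s\geq0\}$ and
$P_0\cap A_y=\{s\leq0\}$. Since $\psi(x)=-y$, we may assume that $\psi$ maps
$A_x$ to $A_y$ by the identity in these coordinates. Choose a Liouville form
$\lambda$ on $S$ that equals $s\,\rmd\theta$ on both annuli and is positive
along~$z$. The only condition for extending these data over the two
complementary regions is that of Stokes's theorem. It holds if
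$\int_z\lambda$ is large and $\int_{\partial S}\lambda$ is larger still. Let
$P$ be the union of $P_0$ with the parts $\{|s|\leq1\}$ of the two annuli.

On the mapping torus $S\times[0,C]/(v,C)\sim(\psi(v),0)$ we use the standard
contact form
\[ \rmd t+(1-\chi(t))\lambda+\chi(t)\psi^*\lambda.\]
Here $C$ is large, and $\chi$ equals $0$ near $t=0$ and $1$ near $t=C$. On
$A_x\times[0,C]$ this form is $\rmd t+s\,\rmd\theta$. Let $\beta\co P\to[0,1]$
be a function of $s$ that is supported in the interior of $A_x$ and equals $1$
for $|s|\leq1$.

The graph of $C\beta$ over $P_0$ closes up smoothly along
$a:=x\times\{C\}=y\times\{0\}$ to an embedded one-holed torus $Q\subset M$.
The induced form is $\lambda+C\,\rmd\beta$. So $Q$ is a ribbon, and its form
equals $s\,\rmd\theta$ near~$a$. For small $\varepsilon>0$, the graph of
$(C-\varepsilon)\beta$ over $P$ is the staircase over $(Q,a)$ with
$f=-\varepsilon\beta$. The graphs of $c\beta$, $0\leq c\leq C-\varepsilon$, form
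an isotopy of ribbons from this staircase to $P\times\{0\}$, which lies in a
page.

By Lemma~\ref{lem:stair} and (R1) we conclude that, for all $m\geq0$,
\[ M[Q,t_\delta^mt_a^{-m-j}]=M(S,t_z^mt_x^{-m-j}\psi).\]
Since $\psi(z)=x$, we have
$t_z^mt_x^{-m-j}\psi=t_z^m(t_x^{-j}\psi)t_z^{-m}$. So the right-hand side is
$M(S,t_x^{-j}\psi)$, whatever the value of~$m$. Now (R2) gives
\[ M(Q,t_\delta^mt_a^{-m-j})\preceq M(S,t_x^{-j}\psi).\]
Take $m=2\ell+j$. From $t_a^2\leq t_\delta$ we get
$t_\delta^\ell\leq t_\delta^mt_a^{-m-j}$. As $\ell$ is arbitrary,
Proposition~\ref{prop:genus-one} completes the proof.
\end{proof}

Here is an example. Let $S$ be the surface of genus $2$ with one boundary
component, viewed as the neighbourhood of a chain $c_1,\ldots,c_4$. Let
$R\subset S$ be the neighbourhood of $c_1\cup c_2\cup c_3$, and let $c_5$ be
parallel to one of its two boundary components. Then $c_1,\ldots,c_5$ is a
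chain, and $c_1,c_3,c_5$ bound a pair of pants $P_0$ with connected complement.
We give these three curves the boundary orientation. Set
\begin{equation}
\label{eqn:psi}
\psi=(t_2t_1t_3t_2)\,(t_4t_3t_5t_4)\,(t_2t_1^2t_2).
\end{equation}
By the braid relations, the first factor exchanges $c_1$ and $c_3$ and
fixes~$c_5$. The second exchanges $c_3$ and $c_5$ and fixes~$c_1$. Both respect
the orientations, since $c_1+c_3+c_5=0$ is the only relation between these
curves in homology. The third factor equals $(t_1t_2)^3t_1^{-2}$, so it reverses
$c_1$ and fixes~$c_5$. Thus $\psi(c_5)=c_1$ and $\psi(c_1)=-c_3$. As $\psi$ is a
positive word, $M(S,\psi)$ is Stein fillable. Therefore
\begin{equation}
\label{eqn:max}
M(S,t_1^{-j}\psi)\text{ is maximal for all }j\geq0.
\end{equation}

\begin{prop}
\label{prop:seed}
The manifold $M(Q,t_\delta^2t_bt_a^{-m})$ is maximal for every $m\in\Z$.
\end{prop}

\begin{proof}
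In $t_1^{-j}\psi$, move the last letter $t_4$ cyclically past the letters
$t_1^{\pm1},t_2$, and use $t_4t_3t_2t_4=t_3t_4t_3t_2$. This gives the conjugate
word
\[ t_1^{-j}\,t_2t_1\,t_3t_4t_3\,t_2t_3t_5\,t_2t_1^2t_2.\]
The surface $S$ is obtained from $R$ by attaching a $1$-handle over which $c_4$
runs once. So we can destabilise and delete~$t_4$. With
$t_3^2t_2t_3=t_2t_3t_2^2$ we find
\[ M(S,t_1^{-j}\psi)=M(R,\;t_1^{-j}\,t_2t_1t_2\,t_3\,t_2^3t_1^2t_2\,t_5).\]

Identify $Q$ with the neighbourhood of $a=c_1$ and $b=c_2$. Passing from $Q$ to
$R$ and adding $t_5$ is a stabilisation of the open book along a boundary
parallel arc. The curve $c_3$ is $c_1$ slid over the new handle, so it is a
Legendrian stabilisation of $c_1$ \cite[Lemma~3.3]{etny04}. By
Lemma~\ref{lem:destab} and~\eqref{eqn:max}, the open book with page $Q$ and
monodromy
\[ t_\delta\,t_a^{-j}\,t_bt_at_b\,t_a\,t_b^3t_a^2t_b \]
is maximal. From $t_bt_at_b^3=t_a^3t_bt_a$ and $t_\delta=(t_a^3t_b)^3$ we get
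\[ t_bt_at_bt_at_b^3t_a^2t_b=t_bt_a^4t_bt_a^3t_b
=(t_bt_at_b^{-1})\,t_a^{-3}t_\delta=t_a^{-1}t_bt_a^{-2}t_\delta.\]
So this monodromy is conjugate to $t_\delta^2t_bt_a^{-j-3}$. That settles the
case $m\geq3$. The other cases follow by adding right-handed twists.
\end{proof}

\subsection{The classification}
Put $\rho=t_\delta^2\phi^{-1}$. By Murasugi's normal form, $\rho$ is conjugate
to $\iota^d\gamma$, where $d\in\Z$ and $\gamma$ is one of the following:
\begin{itemize}
\item[(i)] $t_at_b^{-m_1}\cdots t_at_b^{-m_n}$, with $m_i\geq0$ not all zero;
\item[(ii)] $t_b^m$, with $m\in\Z$;
\item[(iii)] $t_a^{-m}t_b^{-1}$, with $m\in\{1,2,3\}$.
\end{itemize}
The manifold $M(Q,\rho)$ is tight if and only if either $d>0$, or $d=0$ and
$\gamma=t_b^m$ with $m\geq0$; see \cite{bald08,hkm09}. We may assume that
$\phi=t_\delta^2\iota^{-d}\gamma^{-1}$.

Suppose $M(Q,\rho)$ is overtwisted, so that $d\leq0$. In cases (i) and~(iii),
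and in case (ii) with $m<0$, delete from $\iota^{-d}\gamma^{-1}$ all
right-handed twists except one~$t_b$. In case (ii) with $m\geq0$ we have $d<0$,
and hence $\iota^{-d}\gamma^{-1}\geq t_at_b^{-m}$. Either way, $\phi$ lies above
a conjugate of $t_\delta^2t_bt_a^{-m'}$ for some~$m'$. By
Proposition~\ref{prop:seed}, $M(Q,\phi)$ is maximal.

Suppose $M(Q,\rho)$ is tight. If $d=0$, then $\phi\leq t_\delta^2$. The same
holds in case~(iii), because $\iota=t_bt_a^3\,(t_a^{-1}t_bt_a)\,t_a$ shows that
$\gamma^{-1}\leq\iota$. In these cases $M(Q,\phi)\preceq\Sigma(2,3,12)$, which
is not maximal by Section~\ref{subsection:obstructions}. In the remaining cases
we have $\phi\leq\iota^3t_b^n$ for some $n\geq0$. By Baldwin's
computation~\cite{bald08}, the reduced Floer homology of $M(Q,\iota^3t_b^n)$ has
rank~$1$. So this manifold is not maximal by Lemma~\ref{lem:floer}, and neither
is $M(Q,\phi)$.

This proves Theorem~\ref{thm:torus}.

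\section{Proof of Theorem~\ref{thm:brieskorn}}
If $1/p+1/q+2/r\geq1$, then either $p=q=2$, or $(p,q,r)$ is bounded
componentwise by one of the triples~\eqref{eqn:K3}. In the first case the link
is a lens space, which has only finitely many minimal fillings up to
diffeomorphism~\cite{lisc08}. In the second case we apply \eqref{eqn:mono} and
Section~\ref{subsection:obstructions}.

If $1/p+1/q+2/r<1$, then $(p,q,r)$ is componentwise at least one of
\[ (2,3,13),\quad(2,4,9),\quad(3,3,7),\quad(2,5,7),\quad(3,4,5).\]
By~\eqref{eqn:mono} it remains to show that these five links are maximal.

\subsection{The first four links}
We have $\Sigma(2,3,13)=M(Q,t_\delta^2t_at_b)$, which is maximal by
Proposition~\ref{prop:seed}.

For $(2,4,9)$ and $(3,3,7)$ the page is a torus with $N=2$ or $N=3$ holes,
respectively. We have $h=t_{a_1}\cdots t_{a_N}t_b$, where $a=a_1,\ldots,a_N$ are
disjoint curves that meet $b$ once and separate the holes from one another. The
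product $\tau$ of the boundary twists equals $h^4$ or~$h^3$, respectively. So in
both cases the monodromy is~$\tau^2h$. Let $Q$ be the neighbourhood of
$a\cup b$. Cutting the page along $a$ gives a sphere with $N+2$ holes. The daisy
relation~\cite{emv11} on this sphere (the lantern relation if $N=2$) expresses
$t_a^N\tau$ as the product of $t_\delta$ and $N$ right-handed twists along
non-separating curves. Hence
\[ \tau^2h\geq t_\delta^2t_a^{-2N}t_b,\]
and Proposition~\ref{prop:seed} applies again.

For $(2,5,7)$ the page is the surface $S$ of~\eqref{eqn:psi}, and
$h=t_1t_2t_3t_4$. In the braid group we have
$h^5=(t_1t_2t_3)^4\,t_4t_3t_2t_1^2t_2t_3t_4$, and the chain relation gives
$(t_1t_2t_3)^4\geq t_5$. Therefore
\[ h^7=h^2h^5\geq(t_2t_3t_4t_1t_2t_3)\,t_5\,t_4\,t_2t_1^2t_2=\psi.\]
So $\Sigma(2,5,7)$ is maximal by~\eqref{eqn:max}.

\subsection{The link $\Sigma(3,4,5)$}
We show that $\Sigma(2,3,13)\preceq\Sigma(3,4,5)$ by deforming a resolution, an
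idea that goes back to Bogomolov and de Oliveira~\cite{bool97}. Recall that the
contact structure on the link of a normal surface singularity is determined by
the resolution graph~\cite{cnp06}.

Consider the plane cubics $x^3+y^3=sy^2z$. They are cuspidal for $s\neq0$, and
for $s=0$ we get three concurrent lines. Choose ten smooth points on the cubic,
depending holomorphically on small~$s$, such that the three lines carry $3$, $4$
and $3$ of them. Blow up these points. Take an exceptional curve that meets the
third line when $s=0$, and blow up a point of it that is not on the cubic. Call
the resulting surface~$X_s$, and write $T$ for the proper transform of that
exceptional curve.

In $X_0$ the lines become curves $L_1,L_2,L_3$ of self-intersection $-2,-3,-2$
through one point, and the $(-2)$-curve $T$ meets $L_3$ once. Blowing up the
triple point gives the star-shaped graph with centre $-1$ and legs
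$(-3)$, $(-4)$, $(-3,-2)$. This is the graph of $\Sigma(3,4,5)$. So
$L_1\cup L_2\cup L_3\cup T$ has a thin strictly pseudoconvex neighbourhood
$N_0$ with contact boundary $\Sigma(3,4,5)$.

For small $s\neq0$ this deforms to a strictly pseudoconvex domain
$N_s\subset X_s$ with the same contact boundary. It contains $T$ and the proper
transform $G$ of the cubic, but none of the exceptional $(-1)$-curves. We have
$G^2=-1$ and $G\cdot T=1$. Resolving the cusp gives the graph with centre $-1$
and legs $(-2)$, $(-3)$, $(-7,-2)$, which is that of $\Sigma(2,3,13)$. The
smooth points of the cubic form a group isomorphic to~$\C$, with the flex as
origin. After a further small perturbation we may assume that our ten points
are linearly independent over $\Q$ in this group.

We claim that $N_s$ contains no irreducible compact curve $C$ other than $G$
and~$T$. The classes
\[ \epsilon_1=L_1+L_2+L_3=G,\quad \epsilon_2=\epsilon_1+T,\quad
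\epsilon_3=\epsilon_2+L_3,\quad \epsilon_4=\epsilon_3+L_1 \]
form an orthogonal basis of $H_2(N_s)$, with $\epsilon_i^2=-1$ and
$K\cdot\epsilon_i=1$. Write $C=\sum n_i\epsilon_i$. From $C\cdot G\geq0$ and
$C\cdot T\geq0$ we get $n_2\leq n_1\leq0$. The adjunction formula gives
$\sum n_i(n_i-1)\leq2$. Hence $n_1=0$, so $C$ is disjoint from~$G$. Then $C$
comes from a plane curve that meets the cubic only in the ten points. This
gives a non-trivial integral relation between them, a contradiction.

Contracting $G\cup T$ therefore turns $N_s$ into a Stein space with a single
singular point. The complement of a small ball around this point is a Stein
cobordism from $\Sigma(2,3,13)$ to $\Sigma(3,4,5)$. This completes the proof of
Theorem~\ref{thm:brieskorn}.

\section{Proof of Theorem~\ref{thm:bundle}}
The symplectic disc bundle of Euler number $k$ is a cap for $Y_{g,k}$, and its
first Chern class evaluates to $k+2-2g$ on the zero section. For $k\geq2g-2$
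this cap is Calabi--Yau or uniruled, so Section~\ref{subsection:obstructions}
applies.

Now let $k\leq2g-3$. For $k=1$ we have
$Y_{g,1}=\Sigma(2,2g+1,4g+2)$, which is maximal by
Theorem~\ref{thm:brieskorn}. For $k\geq2$ the theorem follows from the next
proposition, since $M(Q,t_\delta^n)$ is maximal for $n\geq3$.

\begin{prop}
\label{prop:degenerate}
If $2\leq k\leq2g$, then $M(Q,t_\delta^{2g-k})\preceq Y_{g,k}$.
\end{prop}

The idea is to degenerate the zero section of the cap into a sphere and $g$
tori. Smoothing a node of a divisor adds a Weinstein handle to its
complement, cf.~\cite{acgmmsw}. We work directly with the contact boundaries.

A \emph{spinal open book} decomposes a $3$-manifold into two parts. The spine
is a circle bundle over a compact surface~$B$. The remainder fibres over
circles, with pages whose boundaries are fibres of the spine. A \emph{Giroux
form} is a contact form whose Reeb field is positively tangent to the fibres
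of the spine and positively transverse to the interiors of the pages. When $B$
is connected with non-empty boundary, Giroux forms exist and determine a unique
contact structure up to isotopy \cite{bavh15,lvw}. On the spine one may take
$\rmd\varphi+C\sigma$, with $\varphi\in\R/\Z$ the fibre coordinate, $\sigma$ a
Liouville form on~$B$, and $C$ arbitrarily large.

\begin{proof}[Proof of Proposition~\ref{prop:degenerate}]
We construct $Y^g\preceq\dots\preceq Y^1\preceq Y^0=Y_{g,k}$. Here $Y^j$ has a
spinal open book with $j$ components $Q\times S^1$, whose spine lies over a
surface $B_j$ of genus $g-j$.

Suppose $Y^j$ is given, with $j<g$. On its spine we use a connection form
$\alpha$ with fibres of length~$1$, such that the $\rmd\alpha$-area of $B_j$ is
greater than~$1$. For $j=0$ that area is $k\geq2$. For $j>0$ we take $C$ large.
Choose a one-holed torus $Q$ of area $1$ in the interior of~$B_j$. Near the
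torus over $\partial Q$ there are coordinates with
\[ \alpha=\rmd\varphi+s\,\rmd\theta,\qquad \theta,\varphi\in\R/\Z,\]
where $Q$ is given by $s\leq0$. The function $\varphi-\theta$ extends to a
trivialisation of the bundle over~$Q$.

Cut along $\{s=0\}$, and reglue so that the base coordinate $\theta'$ on the
side $s\geq0$ matches $\theta-\varphi$ on the side $s\leq0$. On the latter side
we then have $\alpha=(1+s)\,\rmd\varphi+s\,\rmd\theta'$. We round the corner by
using
\[ \mu(s)\,\rmd\varphi+s\,\rmd\theta',\]
where $\mu$ is concave, equal to $1+s$ for $s\leq-\varepsilon$ and to $1$ for
$s\geq\varepsilon$, with $\mu'>0$ for $s<\varepsilon$. This is a Giroux form for
a spinal open book $Y^{j+1}$. Its new pages are the sections over~$Q$, continued
by $\{\theta'=\mathrm{const},\ s\leq\varepsilon\}$.

The regluing map is a Dehn twist along the closed Legendrian leaves
$\{s=0,\ \varphi=\mathrm{const}\}$ of a pre-Lagrangian torus. So it is a contact
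$(\pm1)$-surgery along one such leaf, and the sign is determined by the local
model. It is~$+1$. To check this, perform the same operation on
$Y_{0,2}=\R\mathrm{P}^3$ with a hemisphere in place of~$Q$. The result is the
tight $3$-sphere, which cannot arise from $Y_{0,2}$ by Legendrian surgery. Thus
$Y^j$ is obtained from $Y^{j+1}$ by Legendrian surgery, as required.

It remains to identify~$Y^g$. Let $\zeta$ be the fibre of its spine. Let
$\gamma_i$ be the leaf used in the $i$th step, oriented like $\partial B_g$. The
original bundle has Euler number~$-k$, and each step removed a piece of area~$1$
bounded by a horizontal curve. Hence a section over $B_g$ has boundary curves
$\gamma_i+m_i\zeta$ with $\sum m_i=k-g$. After the regluing, the circle factor
of the $i$th piece $Q\times S^1$ is $\gamma_i+\zeta$. Relative to the section,
this piece therefore has monodromy $t_\delta^{1-m_i}$. We may choose the section
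so that $m_i=1$ for $i\geq2$, and then $1-m_1=2g-k$.

Consequently $Y^g=N[Q,t_\delta^{2g-k}]$, where $N$ is the spinal open book with
trivial monodromies and $Q$ is one of its pages. The manifold $N$ is the
boundary of the Stein domain $Q\times B_g$. By (R2) we have
$M(Q,t_\delta^{2g-k})\preceq Y^g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
Define $g$ by $2g-2=d+\kappa$. By Theorem~\ref{thm:bundle}, the domain can be
enlarged by a Stein cobordism to an exact filling of $Y_{g,d}$. Close this off
with the disc bundle of Euler number~$d$. The complement of the zero section
$D$ is exact, so after rescaling $[\omega]$ is Poincar\'e dual to~$D$. Then
$[\omega]^2=d$, and $K\cdot[\omega]=2g-2-d=\kappa$ by adjunction.
\end{proof}

\end{document}
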